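\documentclass[a4paper,10pt]{amsart}
\usepackage[margin=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Fuk}{\operatorname{Fuk}}
\newcommand{\MF}{\operatorname{MF}}
\newcommand{\sB}{\mathsf{B}}

\begin{document}

\title{Stable homological mirror symmetry for flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Some critical points of Rietsch's mirror of a flag manifold are invisible to the Gelfand-Cetlin torus, and even to every monotone Lagrangian torus. We show that this defect disappears after a symplectic analogue of Kn\"orrer stabilization. For every flag manifold $G/P$, of any Lie type, and every large $m$, we construct a single monotone Lagrangian torus in $G/P\times(G/B)^m$ whose potential function sees all the critical points, degenerate ones included. We deduce homological mirror symmetry for all monotone flag manifolds in stable form: for every value of the quantum parameters, the stabilized Fukaya category of $G/P$ is equivalent to the category of matrix factorizations of Rietsch's superpotential. The ordinary Fukaya category embeds in it as a direct sum of blocks.
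\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

%------------------------------------------------------------
\section{Introduction}

A flag manifold $X=G/P$ is a co-adjoint orbit of the compact form of $G$, and one of its Kirillov-Kostant-Souriau forms represents $c_1(X)$. Rietsch \cite{Ri1} attached to it a subvariety $\check X$ of the Langlands dual group and a function $W_q$ on $\check X$ whose Jacobian ring is the quantum cohomology of $X$. Homological mirror symmetry predicts that the Fukaya category of $X$ is the category of matrix factorizations of $W_q$. In particular, each critical point of $W_q$ should be accounted for by a Lagrangian.

In a toric Fano manifold, one torus accounts for all the critical points. In type $A$, Nishinou-Nohara-Ueda \cite{NNU} computed the potential function of the Gelfand-Cetlin torus, and it may have too few critical points: for $\mathrm{Gr}(2,4)$ it has four out of six. This led Cho-Kim-Oh \cite{CKO} to classify the non-torus Gelfand-Cetlin fibers, with the aim of recovering Rietsch's mirror and its matrix factorizations. Some of these fibers are non-zero objects, by Nohara-Ueda \cite{NU} and, in characteristic two, Evans-Lekili \cite{EL}.

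Over $\C$, the families for which the prediction has been established are, to our knowledge, projective spaces, quadrics (see \cite{Sh}), $\mathrm{Gr}(k,p)$ with $p$ prime \cite{Ca}, and $\mathrm{Gr}(2,n)$ \cite{CGSS,Pi}. A general argument faces three obstacles. No Gelfand-Cetlin system is available in the exceptional types. Quantum cohomology need not be semisimple \cite{CMPS}. Finally, although every cluster chart yields a monotone torus \cite{CKKP}, there are critical points that lie in no cluster chart \cite{CGSS}, and even ones that no monotone torus can detect \cite{Pi}.

In this paper we change the ambient manifold in a way that does not change the mirror category. The mirror of $F=G/B$ has a distinguished non-degenerate critical point $p_+$. Near $\check X\times\{p_+\}^m$, the superpotential of $X\times F^m$ is $W_q$ plus a non-degenerate quadratic form. For even $m$ it therefore has the same matrix factorizations as $W_q$, by Kn\"orrer periodicity. Product tori in $X\times F^m$ see nothing new. In the first part of the paper, we construct a torus that is not a product, and we compute its potential function in all Lie types.

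In the second part, we show that for large $m$ this torus sees \emph{every} critical point of $W_q$. A point of $\check X$ determines a chain of flags of the dual group, and it is missed when one of these flags lies outside the open cell. Each factor $F$ moves the chain by a regular unipotent element $\gamma$, and high powers of $\gamma$ carry any flag into the open cell. We conclude that the summand of the Fukaya category of $X\times F^m$ selected by $p_+$ is the category of matrix factorizations of $W_q$. This summand contains the Fukaya category of $X$ and is unchanged by further stabilization. We do not prove that each of its blocks contains an embedded Lagrangian of $X$ itself. We do prove that nothing else remains of the unstabilized conjecture.

Several ingredients come from earlier work. Our wall-crossing argument follows Auroux \cite{Au}, Seidel \cite{Se} and Pascaleff-Tonkonog \cite{PT}. The use of holomorphic convexity to make a totally real torus Lagrangian goes back to Duval-Sibony \cite{DS}. Computing each term of a potential in a seed adapted to it is the method of Gross-Hacking-Keel-Kontsevich \cite{GHKK}; Kim \cite{Ki} compares their potential with disc counts in type $A$. The algebraic identity in Proposition~\ref{prop_split} is a form of the product of geometric crystals of Berenstein-Kazhdan \cite{BK}, see also Goncharov-Shen \cite{GS}.

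%------------------------------------------------------------
\part{Potential functions of cluster tori}

\section{Introduction to Part 1}\label{sec_intro1}

Let $G$ be a simply connected complex semisimple group with Borel subgroup $B$, simple roots $\alpha_i$ and fundamental weights $\varpi_i$ for $i\in I$. Let $w_0$ be the longest element of the Weyl group, and write $w_0\alpha_i=-\alpha_{i^*}$. Fix a parabolic subgroup $P\supset B$, allowing $P=G$, and put
\[
X=G/P,\qquad F=G/B,\qquad n=\dim_\C X,\qquad N=\dim_\C F.
\]
Let $w$ be the shortest element such that $BwP/P$ is open in $X$. The Schubert divisors of $X$ are the closures $S_j$ of the cells $Bs_jwP/P$, where $j$ runs over $I_X=\{j\in I: s_jw<w\}$. All symplectic forms are normalized by $[\omega]=c_1$. A parameter $q\in(\C^*)^{I_X}$ defines a $B$-field, which gives a curve of class $\beta$ the weight $\prod_jq_j^{\beta\cdot S_j}$. The untwisted theory is the case $q=1$.

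Let $H$ be the Langlands dual group, which is adjoint, with opposite Borel subgroups $H_\pm$ and unipotent radicals $U_\pm$. Fix a pinning, and denote by $e_i(a)$, $f_i(a)$, $\dot s_i$ the images of
\[
\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\a&1\end{pmatrix},\qquad
\begin{pmatrix}0&1\\-1&0\end{pmatrix}
\]
under the $i$-th homomorphism $SL_2\to H$. Reduced words give lifts $\dot\sigma$ of all Weyl group elements $\sigma$. Let $\chi_i\colon U_+\to\C$ be the homomorphism with $\chi_i(e_j(a))=\delta_{ij}a$, and put $\chi=\sum_i\chi_i$. Every $g\in H_-\dot\sigma H_-$ factors uniquely as
\begin{equation}\label{eq_bruhat}
g=\eta(g)\,\kappa(g)^{-1}\dot\sigma,\qquad \eta(g)\in H_-,\quad \kappa(g)\in U_+\cap\dot\sigma U_-\dot\sigma^{-1}.
\end{equation}
Set $\zeta_j=\chi_j\circ\kappa$. These functions are invariant under left multiplication by $H_-$. In this notation, \emph{Rietsch's mirror} of $X$ is
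\[
\check X=U_+\cap H_-\dot wH_-,\qquad W_q=\chi+\sum_{j\in I_X}q_j\zeta_j.
\]
The map $\eta$ identifies it with the usual presentation inside a Borel subgroup \cite{Ri1,Ch1}. For $X=F$ and $q=1$ we write $(\check F,W_F)$.

Fix $m\ge1$, and put $Z=X\times F^m$ and $\ell=n+mN$. A \emph{block word} $(i_1,\dots,i_\ell)$ consists of a reduced word for $w$, called block $0$, followed by $m$ reduced words for $w_0$, called blocks $1,\dots,m$. For $a\in(\C^*)^\ell$, define
\begin{equation}\label{eq_utheta}
u_s=\prod_{k\in\text{block }s}e_{i_k}(a_k),\qquad \theta_{m+1}=1,\qquad \theta_s=\eta(u_s\theta_{s+1}),
\end{equation}
where the product is taken in increasing order of $k$.

\begin{thmx}[Theorem~\ref{thm_potential}]\label{thmA}
Every block word determines a monotone Lagrangian torus $L\subset X\times F^m$ whose potential function, twisted by $q$, is
\[
W_L(a)=\chi(u_0u_1\cdots u_m)+\sum_{j\in I_X}q_j\,\zeta_j(u_0\theta_1)+\sum_{s=1}^m\sum_{j\in I}\zeta_j(u_s\theta_{s+1}).
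\]
\end{thmx}

\begin{example}
For $G=SL_2$, $X=\C P^1$, $m=1$ and $q=1$, we get $W_L=a_1+2a_2+a_2^{-1}+a_1^{-1}a_2^2$. This is the potential of the exotic monotone torus in $S^2\times S^2$ \cite{FOOO}.
\end{example}

Section~\ref{sec_convex} attaches a potential function to a holomorphically convex torus. Section~\ref{sec_cluster} describes a cluster structure on an open subset of $Z$. Section~\ref{sec_wall} compares the tori of different seeds, and Theorem~\ref{thmA} is proved in Section~\ref{sec_calc}.

%------------------------------------------------------------
\section{Holomorphically convex tori}\label{sec_convex}

In this section, we explain how to count discs on a totally real torus without first choosing a symplectic form.

Let $J_0$ be the complex structure of $Z$. Since $TZ$ is globally generated, every rational curve in $Z$ is Fredholm regular and has Chern number at least two. Let $\Omega$ be a rational $\ell$-form on $Z$ with no zeros and with reduced polar divisor $D$. Then $M=Z\setminus D$ is affine. A compact set $C\subset M$ is \emph{$\cO(M)$-convex} if for each $z\notin C$ some $f\in\cO(M)$ has $|f(z)|>\max_C|f|$. Regular and holomorphic functions give the same notion.

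\begin{lemma}\label{lem_runge}
Let $V\subset M$ be open in the classical topology, and let $f_1,\dots,f_d\in\cO(M)$. Suppose that $\Pi=\{z\in V:|f_i(z)|\le1\text{ for all }i\}$ is compact. Then every $\cO(V)$-convex compact subset of $\Pi$ is $\cO(M)$-convex.
\end{lemma}

\begin{proof}
Let $\widehat\Pi$ be the $\cO(M)$-convex hull of $\Pi$. Then $\Pi=\widehat\Pi\cap V$ is open and closed in $\widehat\Pi$. By the Oka-Weil theorem, the function equal to $0$ on $\Pi$ and to $1$ on $\widehat\Pi\setminus\Pi$ is a uniform limit of elements of $\cO(M)$. Hence $\widehat\Pi=\Pi$. The same theorem now approximates elements of $\cO(V)$ by elements of $\cO(M)$, uniformly on $\Pi$.
\end{proof}

Choose a positively curved metric on $K_Z^{-1}$, and put $\psi_0=-\log\|\Omega^{-1}\|^2$. A \emph{K\"ahler potential} will mean a smooth strictly plurisubharmonic function $\psi$ on $M$ that equals $\psi_0$ outside a compact set. With $d^c$ suitably normalized, $dd^c\psi$ extends to a K\"ahler form on $Z$ in the class $c_1(Z)$. By Moser's theorem, this form is isotopic to the product of the monotone Kirillov-Kostant-Souriau forms.

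\begin{lemma}\label{lem_extend}
Let $C\subset M$ be compact and $\cO(M)$-convex, and let $\varphi$ be strictly plurisubharmonic near $C$. Then some K\"ahler potential equals $\epsilon\varphi+\mathrm{const}$ near $C$, with $\epsilon>0$.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1.6]{Ho}, there is a strictly plurisubharmonic exhaustion $\varrho$ of $M$ that is negative on $C$ and such that $\varphi$ is defined near $\{\varrho\le0\}$. Let $h$ be a smooth convex function that is constant on $(-\infty,0]$ and has $h'>0$ elsewhere. Let $\vartheta$ be a cutoff function equal to $1$ near $\{\varrho\le0\}$. For small $\epsilon$, the function $\varphi_1=h(\varrho)+\epsilon\vartheta\varphi$ is strictly plurisubharmonic on $M$. Repeat this with $(\varphi,\varrho)$ replaced by $(\varphi_1,\psi_0-c)$ for a large constant $c$, taking $h$ of slope one near $+\infty$, and add a constant.
\end{proof}

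\begin{definition}
A \emph{convex torus} is a totally real, $\cO(M)$-convex $\ell$-torus $L\subset M$ on which the phase $L\to S^1$ of $\Omega$ is null-homotopic. We give it the standard spin structure.
\end{definition}

The squared distance to a convex torus $L$ is strictly plurisubharmonic near $L$, and its differential vanishes along $L$. So Lemma~\ref{lem_extend} gives a K\"ahler potential $\psi$ for which $d^c\psi|_L$ is exact. For any such $\psi$, the torus $L$ is Lagrangian. Stokes' theorem and the condition on the phase give
\[
\omega(\beta)=\beta\cdot D,\qquad \mu(\beta)=2\,\beta\cdot D\qquad\text{for }\beta\in\pi_2(Z,L).
\]
Thus $L$ is monotone. For $\mu(\beta)=2$, let $n_\beta$ be the signed number of discs in the class $\beta$ through a point of $L$. It does not depend on $\psi$, because an almost complex structure close to $J_0$ is tamed by both of two given forms.

Let the almost complex structure converge to $J_0$. The area of $\beta$ is minimal and $J_0$ has no spheres of area one, so there is no bubbling. Hence $n_\beta\ne0$ implies that $\beta$ contains a $J_0$-holomorphic disc, and these discs compute $n_\beta$ when they are regular. Such a disc meets exactly one component of $D$. We therefore have
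\[
W_L=\sum_{E}W_{L,E},\qquad W_{L,E}=\sum_{\mu(\beta)=2,\ \beta\cdot E=1}n_\beta\,y^{\partial\beta},
\]
where $E$ runs over the components of $D$ and $y\in H^1(L;\C^*)$.

\emph{Each $W_{L,E}$ is constant along a smooth family $L_\tau$ of convex tori.} Indeed, for $\tau$ near $\tau_0$, a diffeomorphism close to the identity carries $L_{\tau_0}$ to $L_\tau$. It pulls back almost complex structures near $J_0$ to structures tamed by the form chosen for $L_{\tau_0}$.

The next statement is the general wall-crossing formula of \cite[Theorem 1.1]{PT}, taken one divisor at a time.

\begin{proposition}\label{prop_principle}
Let $C=\{\varphi\le c\}\subset M$ be an $\cO(M)$-convex Stein domain. Let $L_0,L_1$ be convex tori in its interior that are exact for $d^c\varphi$, with local systems $y_0,y_1$. If the Floer cohomology of $(L_0,y_0)$ and $(L_1,y_1)$ in $C$ is non-zero, then $W_{L_0,E}(y_0)=W_{L_1,E}(y_1)$ for every $E$.
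\end{proposition}

\begin{proof}
Extend $\epsilon\varphi$ by Lemma~\ref{lem_extend}, and make the tori transverse by a Hamiltonian isotopy inside $C$. Form their Floer complex in $Z$, using generic almost complex structures that are close to $J_0$ and equal to $J_0$ outside the interior of $C$. This suffices for transversality, since the only curves avoiding the interior of $C$ are $J_0$-spheres. Weight a strip $u$ by $\prod_Et_E^{u\cdot E}$, with formal variables $t_E$. Positivity of intersections and the usual analysis of disc bubbles give
\[
d=d_0+\sum_Et_Ed_E+\cdots,\qquad d^2=\pm\sum_Et_E\bigl(W_{L_0,E}(y_0)-W_{L_1,E}(y_1)\bigr)\,\mathrm{id}.
\]
A strip counted by $d_0$ lies in $M$. It stays in $C$, by the maximum principle applied to functions that separate $C$ from outside points. So $d_0$ is the Floer differential in $C$. The coefficient of $t_E$ in $d^2$ is $d_0d_E+d_Ed_0$. Hence the scalar $W_{L_0,E}(y_0)-W_{L_1,E}(y_1)$ annihilates the non-zero cohomology of $d_0$.
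\end{proof}

%------------------------------------------------------------
\section{Cluster structures on products of flag manifolds}\label{sec_cluster}

We now choose $\Omega$, and recall the cluster structure on the resulting variety $M$.

\subsection{An open cell in $Z$}
Let $\mathsf s_i(x)$ and $\mathsf n_i(t)$ be the images of $\left(\begin{smallmatrix}x&-1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$ under the $i$-th homomorphism $SL_2\to G$. For a block word, put $g_k=\mathsf s_{i_1}(x_1)\cdots\mathsf s_{i_k}(x_k)$. By the Bruhat decomposition,
\[
\C^\ell\to Z,\qquad x\mapsto(g_nP,\ g_{n+N}B,\ \dots,\ g_{n+mN}B)
\]
is an open embedding. Its image consists of the points $(z,B_1,\dots,B_m)$ such that $z$ lies in the open Schubert cell and consecutive flags among $B_0,B_1,\dots,B_m$ are opposite. Here $B_0$ is the lift of $z$ to $BwB/B$. The components of the complement are
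\begin{itemize}
\item $E_{0,j}=S_j\times F^m$ for $j\in I_X$;
\item $E_{s,j}$ for $1\le s\le m$ and $j\in I$, the closure of the locus where $(B_{s-1},B_s)$ has relative position $s_jw_0$.
\end{itemize}
A braid move replaces the coordinates $x_k$ in the affected segment by new coordinates with the same product. From now on, a \emph{word} is any word obtained from a block word by braid moves. All words give coordinates on the same cell.

Let $\Delta_i$ be the principal minor on $G$ of weight $\varpi_i$, and put
\[
\Omega=\frac{dx_1\wedge\dots\wedge dx_\ell}{\prod_{i\in I}\Delta_i(g_\ell)},\qquad M=\Bigl\{x\in\C^\ell:\prod_{i\in I}\Delta_i(g_\ell)\ne0\Bigr\}.
\]
The closure $D_i$ of $\{\Delta_i(g_\ell)=0\}$ is the pull-back of an opposite Schubert divisor of the last factor.

Let $k^-$ and $k^+$ be the previous and the next position carrying the letter $i_k$. The position $k$ is \emph{mutable} if $k^+$ exists, and \emph{frozen} otherwise. Put
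\[
A_k=\Delta_{i_k}(g_k),\qquad \xi_k=A_k/A_{k^-},
\]
with $A_{k^-}=1$ if $k^-$ does not exist. Let $U$ be the unipotent radical of $B$. We have $\mathsf s_i(\xi)\in\mathsf n_i(\xi^{-1})\alpha_i^\vee(\xi)U$, and left multiplication by an element of $U$ translates the parameter $x$ of $\mathsf s_i(x)U$. By induction on $k$, the difference $x_k-\xi_k$ is a Laurent polynomial in $\xi_1,\dots,\xi_{k-1}$, and
\begin{equation}\label{eq_t}
g_k\in\mathsf n_{i_1}(t_1)\cdots\mathsf n_{i_k}(t_k)\prod_{l\le k}\alpha_{i_l}^\vee(\xi_l)\cdot U,\qquad\text{where}\quad t_k^{-1}=\xi_k\prod_{l<k}\xi_l^{\langle\alpha_{i_k},\alpha_{i_l}^\vee\rangle}.
\end{equation}
So $(A_k)$, $(\xi_k)$ and $(t_k)$ are three systems of monomial coordinates on one open torus in $M$, and $\Omega=\pm\bigwedge_kd\log t_k$.

\begin{lemma}\label{lem_val}
Consider a block word. Suppose that $k$ is the first position of block $s$ and $i_k=j$, or that $k=\ell$, $s=m$ and $i_\ell=j^*$. Then the coordinates $t$ identify the generic point of $\{t_k=0\}$ with that of $E_{s,j}$. This remains true after braid moves to the right of $k$.
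\end{lemma}

\begin{proof}
The products of the $\mathsf n_{i_l}(t_l)$ define a birational morphism $\C^\ell\to Z$. Such a product along a reduced word for $\sigma$ fills a dense subset of $B\sigma B/B$. Deleting the $k$-th letter turns block $s$ into a reduced word for $s_jw$ if $s=0$, and for $s_jw_0$ otherwise. So $\{t_k=0\}$ dominates $E_{s,j}$, and the morphism is an isomorphism at its generic point. A braid move only changes the $t_l$ of its own segment, birationally among themselves.
\end{proof}

It follows that $\Omega$ has no zeros, and that its polar divisor is $D=\sum D_i+\sum E_{s,j}$. Thus Section~\ref{sec_convex} applies to $M=Z\setminus D$.

\subsection{Seeds and mutations}
For mutable $k$, define a monomial $r_k$ and integers $b_{lk}$ by
\[
r_k=\frac{t_{k^+}}{t_k}=\prod_lA_l^{b_{lk}}.
\]
The functions $A_l$ and the skew-symmetrizable exchange matrix $(b_{lk})$ form the \emph{seed} of the word \cite{BFZ}. Write $[b]_+=\max(b,0)$. Mutation at $k$ replaces $A_k$ by
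\[
A_k'=A_k^{-1}(1+r_k)\prod_lA_l^{[-b_{lk}]_+}.
\]
It replaces $r_k$ by $r_k^{-1}$, and $r_l$ by $r_l\,r_k^{[b_{kl}]_+}(1+r_k)^{-b_{kl}}$ for $l\neq k$. In every seed obtained by mutations, $\Omega=\pm\bigwedge d\log A_l$, and the $r_k$ are part of a basis of the lattice of monomials. Both facts hold for the seed of a word and are preserved by mutation.

We also attach dual variables $y_1,\dots,y_\ell$ to a seed. They mutate by
\begin{equation}\label{eq_ymut}
y_k'=y_k^{-1},\qquad y_l'=y_l\,y_k^{[b_{lk}]_+}(1+y_k)^{-b_{lk}}\quad(l\ne k).
\end{equation}
For the seed of a word, define $a_1,\dots,a_\ell$ by $y_k=a_k/a_{k^+}$ for mutable $k$, and $y_k=a_k$ for frozen $k$. We need the following known facts.

\begin{theorem}[\cite{FG,SW,GHKK}]\label{thm_cluster}\leavevmode
\begin{enumerate}
\item The ring $\cO(M)$ consists of the rational functions that are Laurent polynomials in every seed.
\item If two words differ by a braid move, their seeds are related by a sequence of mutations and a relabeling. Along this sequence, \eqref{eq_ymut} composes to Lusztig's transformation for $H$. That is, it changes only the $a_k$ in the affected segment, and preserves the product of the $e_{i_k}(a_k)$ over that segment.
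\item For every seed and every $l$, there is a regular function $A_l^\dagger=A_l^{-1}\Phi_l(r)$ on $M$. Here $\Phi_l$ is a polynomial in the $r_k$ with constant term $1$, in which no monomial $r_k^d$ with $k\ne l$ and $d>0$ occurs.
\end{enumerate}
\end{theorem}

The variety $M$ is a double Bott-Samelson cell, and (1) is \cite[Theorem 1.1]{SW}, see also \cite[\S3]{CGG}. For (2), see \cite[\S3]{FG} and \cite[\S3]{SW}. The sequences have lengths $0,1,3,10$, and the same sequence serves for $G$ and for $H$; compare \cite[Appendix B]{LO} for $G_2$. The $y_k^{-1}$ are the coordinates of \cite{FG} for $H$. For the word $(1,2,1)$ of type $A_2$, for instance, $r_1=A_2/A_3$, and \eqref{eq_ymut} gives
\[
(a_1',a_2',a_3')=\Bigl(\frac{a_2a_3}{a_1+a_3},\ a_1+a_3,\ \frac{a_1a_2}{a_1+a_3}\Bigr).
\]
In (3), take $\Phi_l=1$ for frozen $l$. For mutable $l$, the function $A_l^\dagger$ is, up to frozen factors, the cluster variable whose $g$-vector is minus the $l$-th basis vector. It exists because the Donaldson-Thomas transformation is a cluster transformation \cite[\S4]{SW}. The polynomial $\Phi_l$ is its $F$-polynomial. The two stated properties follow from \cite[Conjectures 5.4, 6.10 and 7.12]{FZ}, which hold by \cite{NZ,GHKK}.

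%------------------------------------------------------------
\section{Wall-crossing between cluster tori}\label{sec_wall}

In this section, we attach a convex torus to each seed and show that mutation acts on its potential function by \eqref{eq_ymut}.

\begin{lemma}\label{lem_torus}
For each seed there is $\delta>0$ such that $\{|A_l|=R_l\text{ for all }l\}$ is a convex torus whenever all $|r_k|\le\delta$ on it.
\end{lemma}

\begin{proof}
Let $V=\{R_l/4<|A_l|<4R_l\text{ for all }l\}$. For small $\delta$, we have $|\Phi_l-1|<1/4$ on $V$. Then
\[
\Pi=\{z\in V:\ |A_l|\le2R_l,\ |A_l^\dagger|\le2/R_l\text{ for all }l\}
\]
is a compact neighborhood of the torus, and Lemma~\ref{lem_runge} applies. The phase of $\Omega$ is constant on the torus.
\end{proof}

The admissible vectors $(\log R_l)$ form a translate of a full-dimensional convex cone. So the potentials of these \emph{cluster tori} depend only on the seed, and we denote them by $W_E$. We regard $y_l$ as the holonomy along the circle that rotates $A_l$ and fixes the other cluster variables. For the seed of a word, $a_k$ is then the holonomy along the circle that rotates only $\xi_k$.

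\begin{proposition}\label{prop_wall}
If two seeds are related by the mutation at $k$, then for every $E$ their potentials $W_E$ are related by \eqref{eq_ymut}.
\end{proposition}

\begin{proof}
Let $Q\subset M$ be the open set where $A_l\ne0$ for all $l\ne k$. By Theorem~\ref{thm_cluster}(1), $\cO(Q)$ is generated by $A_k$, $A_k'$ and the $A_l^{\pm1}$ with $l\ne k$. Put
\[
x=A_k,\qquad x'=A_k'\prod_lA_l^{-[-b_{lk}]_+},\qquad r=r_k.
\]
Complete $r$ to a basis $r,c_1,\dots,c_{\ell-2}$ of the monomials in the $A_l$ with $l\ne k$. Then
\[
Q=\{xx'=1+r,\ r\ne0\}\times(\C^*)^{\ell-2}.
\]

\smallskip
\noindent\textbf{Step 1. The local model.}
Let $\mathfrak c\subset\C^*\setminus\{-1\}$ be a simple loop around $0$, and let $h>0$ be a smooth function on it. Consider the totally real torus
\[
T(\mathfrak c,h)=\{r\in\mathfrak c,\ |x|=h(r),\ |c_1|=\dots=|c_{\ell-2}|=1\}.
\]
It is $\cO(Q)$-convex. Indeed, its hull lies over $\mathfrak c$, and Laurent polynomials in $r$ are dense among the continuous functions on $\mathfrak c$. So $|x|\le h$ and $|x'|\le|1+r|/h$ on the hull, which forces equality in both.

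Put $\varphi=|x|^2+|x'|^2+(\log|r|)^2+\sum(\log|c_i|)^2$. For $h=|1+r|^{1/2}$, the restriction of $d^c\varphi$ to the torus is the pull-back of $d^c(2|1+r|+(\log|r|)^2)$ from $\mathfrak c$. The period of this form takes all real values in each isotopy class of loops. We thus obtain exact tori $L_-$ and $L_+$, whose loops respectively do not enclose and do enclose $-1$. Up to the last factor, these are the exact Chekanov and Clifford tori.

Let $(y_x,y_r)$ be the holonomies on $L_-$ dual to $(\arg x,\arg r)$. Let $(y'_{x'},y'_r)$ be those on $L_+$ dual to $(\arg x',\arg r)$. By \cite[Lecture 11]{Se} and \cite{PT}, the Floer cohomology of $L_-$ and $L_+$ in $Q$ is non-zero when
\begin{equation}\label{eq_local}
y'_{x'}=y_x^{-1},\qquad y_r=y'_r(1+y'_{x'}),
\end{equation}
and the holonomies along the last factor agree. The second equation equates the potentials of the two tori in $\C^2$.

\smallskip
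\noindent\textbf{Step 2. Making the local model convex in $M$.}
Take $\delta<1$ as in Lemma~\ref{lem_torus} for both seeds. Through tori $T(\mathfrak c,h)$, join $L_-$ to the torus with $|x|=1$, $|r|=\delta$, and join $L_+$ to the torus with $|x'|=1$, $|r|=\delta^{-1}$. Let $C$ be a regular sublevel set of $\varphi$ containing both isotopies in its interior. It is $\cO(Q)$-convex.

Choose a cocharacter $\lambda$ of the seed torus with $\langle\lambda,r_k\rangle=0$ and $\langle\lambda,r_l\rangle>0$ for all mutable $l\ne k$. It acts on $Q$. Pull back the regular functions
\[
A_1,\dots,A_\ell,\qquad A_k',\qquad A_l^\dagger\quad(l\ne k)
\]
by $\lambda(\epsilon)$, and rescale each by a suitable power of $\epsilon$. By Theorem~\ref{thm_cluster}(3), as $\epsilon\to0$ they converge on compact subsets of $Q$ to $A_1,\dots,A_\ell$, $A_k'$ and the $A_l^{-1}$. These limits form a proper map $\Psi\colon Q\to\C^{2\ell}$.

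Choose $R$ with $\|\Psi\|_\infty<R$ on $C$. For small $\epsilon$, the subset of $\{\|\Psi\|_\infty<3R\}$ on which the rescaled functions have modulus at most $2R$ is compact and contains $C$. By Lemma~\ref{lem_runge}, the domain $\lambda(\epsilon)C$ and all tori in the translated isotopies are $\cO(M)$-convex. The translation multiplies $r_l$ and $r_l'$, for $l\ne k$, by positive powers of $\epsilon$. So the translated isotopies end at cluster tori of the two seeds.

\smallskip
\noindent\textbf{Step 3. The change of variables.}
By Proposition~\ref{prop_principle}, the two potentials $W_E$ agree under \eqref{eq_local}. We have $y_k=y_x$ and $y_k'=y'_{x'}$. Let $l\ne k$ and $b=b_{lk}$. Rotating $A_l$ rotates $r$ with weight $b$ and, when $A_k'$ is held fixed, rotates $x'$ with weight $-[-b]_+$. Hence
\[
y_l/y_l'=(y_r/y_r')^{b}\,(y_k')^{[-b]_+}=(1+y_k^{-1})^b\,y_k^{-[-b]_+},
\]
which is \eqref{eq_ymut}.
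\end{proof}

Let $v$ be a primitive cocharacter of a seed torus. Choose monomial coordinates $c_1,\dots,c_\ell$ with $\langle v,c_i\rangle=\delta_{1i}$. We say that $E$ \emph{has vector $v$} if these coordinates identify the generic point of $\{c_1=0\}$ with that of $E$. In that case $\langle v,A_l\rangle$ is the order of $A_l$ along $E$.

\begin{proposition}\label{prop_opt}
Suppose that $E$ has vector $v$ in a seed, and that $\langle v,r_k\rangle\ge0$ for all mutable $k$. Then in this seed $W_E=\prod_ly_l^{\langle v,A_l\rangle}$.
\end{proposition}

\begin{proof}
Let $M_E$ be the complement in $Z$ of the other components of $D$. The coordinates $c$ give an open embedding into $M_E$ of $\C\times(\C^*)^{\ell-1}$ minus a proper closed subvariety $S$ of $\{c_1=0\}$. The amoeba of $S$ lies within bounded distance of a finite union of hyperplanes. So, for any $\delta$, we can choose a cluster torus $\{|c_i|=R_i\}$ such that
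\[
V=\{|c_1|<4R_1,\ \ R_i/4<|c_i|<4R_i\text{ for }i\ge2\}
\]
misses $S$. By hypothesis, the $r_k$ are holomorphic on $V$, and they are uniformly small there when $\delta$ is small.

For each monomial $c$, a product of functions $A_l$ and $A_l^\dagger$ gives $\tilde c=c\,\Phi(r)\in\cO(M)$ with $\Phi(0)=1$. For $c=c_1$ and for $c=c_i^{\pm1}$ with $i\ge2$, the function $\tilde c$ has no pole along $E$, so it is regular on $M_E$. Let $\Pi$ be the subset of $V$ where each of these $|\tilde c|$ is at most twice the value of $|c|$ on the torus. For small $\delta$, it is compact and contains the torus.

A $J_0$-disc in $M_E$ with boundary on the torus satisfies the same inequalities, by the maximum principle. The preimages of $V$ and of $\Pi$ therefore coincide, so by connectedness the disc lies in $V$. If it meets $E$ once, then $c_1$ is a Blaschke product of degree one on it, and the other $c_i$ are constant. These discs are regular and give $n_\beta=1$ \cite{CO}.
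\end{proof}

%------------------------------------------------------------
\section{Calculation of the potential function}\label{sec_calc}

We compute each $W_E$ in a convenient seed, and then write the answer in a form that is invariant under braid moves. For any word and any $a\in(\C^*)^\ell$, define $\eta_k\in H_-$ and $z_k\in\C$ by descending induction:
\begin{equation}\label{eq_z}
\eta_{\ell+1}=1,\qquad e_{i_k}(a_k)\,\eta_{k+1}=\eta_k\,e_{i_k}(-z_k)\,\dot s_{i_k}.
\end{equation}

\begin{lemma}\label{lem_z}\leavevmode
\begin{enumerate}
\item Suppose that $(i_k,\dots,i_{k'})$ is a reduced word for $\sigma$, and put $g=e_{i_k}(a_k)\cdots e_{i_{k'}}(a_{k'})\,\eta_{k'+1}$. Then $\eta_k=\eta(g)$ and $z_k=\zeta_{i_k}(g)$. If $\sigma=w_0$ and $i_{k'}=j^*$, then also $z_{k'}=\zeta_j(g)$.
\item The function $z_k$ is unchanged by braid moves to the right of $k$.
\item We have $z_\ell=a_\ell^{-1}$. If $i_k=i_{k+1}=j$, then
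\[
z_k=\Bigl(\frac1{a_k}+\frac1{a_{k+1}}\Bigr)\prod_{l>k}a_l^{d_l},\qquad d_l=\langle s_{i_{k+1}}\cdots s_{i_{l-1}}\alpha_{i_l},\alpha_j^\vee\rangle.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq_z}, $g=\eta_k\prod_{l=k}^{k'}e_{i_l}(-z_l)\dot s_{i_l}$. Move all the $\dot s_{i_l}$ to the right. This gives \eqref{eq_bruhat}, with $\kappa(g)^{-1}$ written as a product of elements of distinct root subgroups. The first factor is $e_{i_k}(-z_k)$. If $\sigma=w_0$, the last factor is $e_j(-z_{k'})$. This proves (1). It shows that $\eta_{k+1}$ is unchanged by a braid move to the right of $k$, which proves (2).

For (3), regard $\alpha_i$ as a coroot and $\alpha_i^\vee$ as a root of $H$. Write $\eta_k=\nu_k\tau_k$, with $\nu_k\in U_-$ and $\tau_k$ in the maximal torus. Let $\chi_i^-$ be the analogue of $\chi_i$ on $U_-$. We have the $SL_2$ identities
\[
e_i(a)=f_i(a^{-1})\,\alpha_i(a)\,\dot s_i\,f_i(a^{-1}),\qquad \dot s_if_i(z)=e_i(-z)\dot s_i.
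\]
Substituting them in \eqref{eq_z} gives, for $i=i_k$,
\[
z_k=\alpha_i^\vee(\tau_{k+1})\bigl(a_k^{-1}+\chi_i^-(\nu_{k+1})\bigr),\qquad \tau_k=\alpha_i(a_k)\,s_i(\tau_{k+1}),\qquad \chi_i^-(\nu_k)=a_k^{-1}.
\]
The middle equation yields $\alpha_j^\vee(\tau_{k+1})=\prod_{l>k}a_l^{d_l}$, and (3) follows.
\end{proof}

\begin{theorem}[Theorem~\ref{thmA}]\label{thm_potential}
Let $L$ be a cluster torus of the seed of a block word. In the notation of \eqref{eq_utheta},
\begin{equation}\label{eq_pot}
W_{D_i}=\chi_i(u_0\cdots u_m),\qquad W_{E_{s,j}}=\zeta_j(u_s\theta_{s+1}).
\end{equation}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop_wall} and Theorem~\ref{thm_cluster}(2), both sides of each formula are invariant under braid moves inside the blocks. So we may choose the block word separately for each divisor.

\smallskip
\noindent\textbf{Case 1. $E=D_i$.}
Choose the radii so that $1\ll|\xi_1|\ll\dots\ll|\xi_\ell|$. By \eqref{eq_t}, $r_k$ is $\xi_{k^+}^{-1}$ times a monomial in earlier $\xi_l$, so all $r_k$ are small. Moreover, $x_k/\xi_k$ is close to $1$ on the set $V$ of Lemma~\ref{lem_torus}. For $0\le\tau\le1$, consider the torus on which the coordinates $(1-\tau)\xi_k+\tau x_k$ have the chosen radii. It lies in $\Pi$ and is $\cO(V)$-convex, so it is a convex torus.

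We may therefore replace $L$ by a product of circles in the coordinates $x_k$. The discs contributing to $W_{D_i}$ avoid all $E_{s,j}$, so they lie in $\C^\ell$. They are the standard coordinate discs, which are regular and count $+1$ \cite{CO}. The $k$-th one has boundary monomial $a_k$. It meets $D_i$ exactly when $i_k=i$, because $\Delta_i(g_\ell)=\prod_{i_k=i}\xi_k$. Hence $W_{D_i}=\sum_{i_k=i}a_k$, as claimed.

\smallskip
\noindent\textbf{Case 2. $E=E_{m,j}$.}
Choose $i_\ell=j^*$. By Lemma~\ref{lem_val}, $E$ is given by $t_\ell=0$, so each $r_k=t_{k^+}/t_k$ has non-negative order along $E$. By \eqref{eq_t}, $A_\ell$ has order $-1$, and the other $A_l$ have order $0$. Proposition~\ref{prop_opt} and Lemma~\ref{lem_z} give $W_E=a_\ell^{-1}=z_\ell=\zeta_j(u_m)$.

\smallskip
\noindent\textbf{Case 3. $E=E_{s,j}$ with $s<m$.}
Let $k$ be the first position of block $s$, and choose $i_k=j$. By Lemma~\ref{lem_z}(1), we must show that $W_E=z_k$.

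The rest of block $s$ is a reduced word for some element $\sigma$. After braid moves, block $s+1$ begins with a reduced word for $\sigma^{-1}w_0$. These two words together form a reduced word for $w_0$, which further braid moves make begin with $j$. All these moves are to the right of $k$. By Lemmas~\ref{lem_val} and \ref{lem_z}(2), we may therefore assume that $i_{k+1}=j$, and $E$ is still given by $t_k=0$.

Write $v$ for the order along $E$. By \eqref{eq_t}, $v(\xi_l)=0$ for $l<k$ and $v(\xi_k)=-1$. For $l>k$, the equation $v(t_l)=0$ says that the partial sum $\sum_{l'\le l}v(\xi_{l'})\alpha_{i_{l'}}^\vee$ is the reflection of the previous one by $s_{i_l}$. So $v(\xi_l)=d_l$ for $l>k$.

We have $r_k=t_{k+1}/t_k=A_{k^-}/A_{k+1}$. Mutate at $k$. The only ratios that change become
\[
r_k'=\frac{t_k}{t_{k+1}},\qquad r_{k^-}'=\frac{t_k+t_{k+1}}{t_{k^-}},\qquad r_{k+1}'=\frac{t_{(k+1)^+}}{t_k+t_{k+1}},
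\]
whenever they exist. So every $r_l'$ has non-negative order along $E$. Next, $A_k'=A_k^{-1}A_{k^-}(1+r_k^{-1})$, and the last factor equals $1$ on $E$. So $E$ has a vector in the new seed as well, with $v(A_k')=1$.

Now $v(A_l)=0$ for $l<k$, $v(A_k)=-1$ and $v(A_{k+1})=1$. Also $y_k'=y_k^{-1}$, $y_{k+1}'=y_{k+1}(1+y_k)$ and $y_l'=y_l$ for $l>k+1$. Propositions~\ref{prop_opt} and \ref{prop_wall} give
\[
W_E=y_k'\prod_{l>k}(y_l')^{v(A_l)}=(1+y_k)\prod_ly_l^{v(A_l)}=\Bigl(1+\frac{a_k}{a_{k+1}}\Bigr)\prod_la_l^{v(\xi_l)}.
\]
By Lemma~\ref{lem_z}(3), this is $z_k$.
\end{proof}

The $B$-field multiplies $W_{E_{0,j}}$ by $q_j$. Summing \eqref{eq_pot} with these weights proves Theorem~\ref{thmA}.

%------------------------------------------------------------
\part{Split-generation and mirror symmetry}

\section{Introduction to Part 2}\label{sec_intro2}

For a closed simply connected monotone manifold $Y$, let $\Fuk(Y)$ denote the split-closed derived monotone Fukaya category over $\C$ \cite{Sh}. It is $\mathbb Z/2$-graded, and we take the sum over all values of the curvature. It has one summand for each local factor of $QH^*(Y)$. The link between potential functions and these summands is a theorem of J.~Smith.

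\begin{theorem}[Theorems A, C and D in \cite{Sm}]\label{thm_smith}
Let $L\subset Y$ be a monotone Lagrangian torus, and let $\rho$ be an isolated critical point of $W_L$.
\begin{enumerate}
\item The closed-open map identifies a local factor $Q_\rho$ of $QH^*(Y)$ with the local Jacobian ring of $W_L$ at $\rho$. Distinct critical points give distinct factors. The class of a divisor $E$ disjoint from $L$ is sent to $\sum_\beta(\beta\cdot E)\,n_\beta\,y^{\partial\beta}$.
\item The summand of $\Fuk(Y)$ attached to $Q_\rho$ is split-generated by $(L,\rho)$. It is equivalent to the category of matrix factorizations of the formal germ of $W_L-W_L(\rho)$ at $\rho$.
\item Every non-zero object of this summand split-generates it.
\end{enumerate}
\end{theorem}

The same holds in the presence of a $B$-field \cite[Remark 1.8]{Sm}; we need this only for $q\ne1$. We also use the K\"unneth theorem \cite{Am,Fu,MWW}. It says that taking products of branes defines a fully faithful functor $\Fuk(X)\otimes\Fuk(Y)\to\Fuk(X\times Y)$, compatible with the action of quantum cohomology.

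\begin{definition}
A \emph{stabilizer} is a monotone torus $K\subset Y$ together with a non-degenerate critical point of $W_K$, where $Y$ has even complex dimension. By Theorem~\ref{thm_smith}, it determines an idempotent $e_K$ with $e_KQH^*(Y)=\C$. We write $\Fuk(X,q;K)$ for the summand of $\Fuk(X\times Y,q)$ cut out by $1\otimes e_K$.
\end{definition}

The summand of $\Fuk(Y)$ attached to $e_K$ is the category of finite-dimensional $\mathbb Z/2$-graded vector spaces. Taking the product with its simple object gives fully faithful functors
\[
\Fuk(X,q)\longrightarrow\Fuk(X,q;K)\longrightarrow\Fuk(X,q;K\times K').
\]
If the second functor is an equivalence for every stabilizer $K'$, we call $\Fuk(X,q;K)$ the \emph{stable Fukaya category} $\Fuk^{\mathrm{st}}(X,q)$. It does not depend on $K$, since two choices $K_1,K_2$ can both be compared with $K_1\times K_2$.

On the mirror side, put
\[
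\MF(\check X,W_q)=\bigoplus_{p\in\operatorname{Crit}W_q}\MF\bigl(\widehat\cO_{\check X,p},\,W_q-W_q(p)\bigr).
\]
We call its summands \emph{blocks}. Equivalently, it is the sum of the split-closed singularity categories of the fibers of $W_q$ \cite{Dy,Or}.

Let $p_+$ be the totally positive critical point of $W_F$, see Lemma~\ref{lem_gamma}. The next result says that the torus of Theorem~\ref{thmA} eventually sees any given point of $\check X$.

\begin{thmx}\label{thmB}
Let $S\subset\check X$ be finite. For all large $m$, there is an open embedding $\Theta$ of a neighborhood of $S\times\{p_+\}^m\subset\check X\times\check F^m$ into $(\C^*)^\ell$ such that
\[
W_L\circ\Theta\,(p_0,\dots,p_m)=W_q(p_0)+W_F(p_1)+\dots+W_F(p_m).
\]
\end{thmx}

Taking $P=G$ and $m=1$ in Theorem~\ref{thmA} gives a torus $K\subset F$, whose potential is the restriction of $W_F$ to a chart containing $p_+$. We equip $K$ with the local system $p_+$. Our main theorem is the following.

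\begin{thmx}\label{thmC}
For every flag manifold $X=G/P$ and every $q$, the stable Fukaya category exists, and
\[
\Fuk^{\mathrm{st}}(X,q)\simeq\MF(\check X,W_q).
\]
More precisely, for all large even $m$ it equals $\Fuk(X,q;K^m)$. It is split-generated by the single torus $L\subset X\times F^m$, equipped with one local system for each critical point of $W_q$.
\end{thmx}

This determines every non-zero summand of the ordinary Fukaya category.

\begin{thmx}\label{thmD}
There is a fully faithful functor $\Fuk(X,q)\to\MF(\check X,W_q)$ whose image is a sum of blocks. The summand of $\Fuk(X,q)$ attached to a local factor of $QH^*(X,q)$ is either zero or equivalent to the corresponding block. In the second case, any non-zero object split-generates it.
\end{thmx}

\begin{example}
For $X=\mathrm{Gr}(2,2d)$, the $d$ critical points with critical value zero are detected by no monotone torus in $X$ \cite{Pi}. So the last assertion of Theorem~\ref{thmC} has no analogue without stabilization.
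\end{example}

\begin{example}
Let $X=\mathrm{IG}(2,2d)$ with $d\ge3$, the Grassmannian of isotropic planes in a symplectic vector space. Its quantum cohomology is the product of $\C[\epsilon]/(\epsilon^{d-1})$ and a semisimple algebra \cite{CMPS}. As a hyperplane section of $\mathrm{Gr}(2,2d)$, it contains a vanishing cycle $S^{4d-5}$, of minimal Maslov number $4d-2$. For degree reasons, the Floer cohomology ring of this sphere is $H^*(S^{4d-5})$, which is local and not semisimple. By Theorem~\ref{thmD}, the sphere split-generates a summand of the ordinary Fukaya category, equivalent to the matrix factorizations of an $A_{d-1}$-singularity.
\end{example}

Section~\ref{sec_mirror} collects what we need about the mirror. Theorem~\ref{thmB} is proved in Section~\ref{sec_decomp}, and Theorems~\ref{thmC} and \ref{thmD} in Section~\ref{sec_proof}.

%------------------------------------------------------------
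\section{Critical points of Rietsch's mirror}\label{sec_mirror}

The following result combines Rietsch's description of the critical scheme with Peterson's presentation of quantum cohomology.

\begin{theorem}[\cite{Ri1,Ch1}]\label{thm_rietsch}
For every $q$, the Jacobian ring of $W_q$ is isomorphic to $QH^*(X,q)$. In particular, the critical points of $W_q$ are isolated, and their Milnor numbers add up to $\dim H^*(X;\C)$.
\end{theorem}

Let $U_+^{>0}$ and $U_-^{>0}$ be the sets of products of the $e_i(a)$, respectively the $f_i(a)$, with $a>0$, along a reduced word for $w_0$. They are semigroups that do not depend on the word, and $U_-^{>0}\subset H_+\dot w_0H_+$ \cite{Lu}. Write $\sB_-=H_-$ and $\sB_+=\dot w_0H_-$ for the two standard points of $H/H_-$.

\begin{lemma}\label{lem_gamma}
The function $W_F$ has a non-degenerate critical point $p_+\in U_+^{>0}$. The element $\gamma=\eta(p_+)$ lies in $U_-^{>0}$, and $\gamma^m\sB\to\sB_-$ as $m\to\infty$ for every $\sB\in H/H_-$.
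\end{lemma}

\begin{proof}
A critical point in $U_+^{>0}$ exists by \cite[\S11]{Ri2}, see also \cite{Ch2}. In the coordinates $a_k$, each $\zeta_j$ is a generalized minor divided by a monomial, so its coefficients are non-negative \cite{BZ}. Since $W_F$ also contains $a_1+\dots+a_N$, its Hessian in the variables $\log a_k$ is positive definite at $p_+$.

We recall from \cite{Ri1} why $\gamma$ is unipotent. Let $f\in\mathfrak u_-$ be the principal nilpotent element whose pairing with $\mathfrak u_+$ under the Killing form is $d\chi$. The map $\eta$ identifies $\check F$ with the transverse intersection $H_-\cap U_+\dot w_0^{-1}U_+$. It identifies $W_F$ with the restriction of the function $u\dot w_0^{-1}u'\mapsto\chi(u)+\chi(u')$. Translate tangent spaces at $\gamma$ to the identity on the right. Since $\gamma$ is critical, the differential of this function on $\mathfrak u_+\oplus\mathrm{Ad}_\gamma\mathfrak u_+$ extends to a linear form vanishing on $\mathrm{Lie}\,H_-$. Such a form is an element of $\mathfrak u_-$. Restriction to the first summand shows that this element is $f$, and restriction to the second shows that it is $\mathrm{Ad}_\gamma f$. So $\gamma$ centralizes $f$. As $H$ is adjoint, $\gamma\in U_-$.

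Next, $\gamma\sB_+=p_+\sB_-$, and $U_+^{>0}\sB_-=U_-^{>0}\sB_+$ by \cite[Theorem 8.7]{Lu}. Hence $\gamma\in U_-^{>0}$. In particular, $\gamma$ is a regular unipotent element, so $\sB_-$ is its only fixed flag. For any $\sB$, the morphism $\tau\mapsto\exp(\tau\log\gamma)\sB$ extends to $\tau=\infty$. Its value there is fixed by $\gamma$, so it is $\sB_-$.
\end{proof}

%------------------------------------------------------------
\section{Decomposition of the potential function}\label{sec_decomp}

In this section, we split $W_L$ as a sum of superpotentials, and we show that the splitting is defined at the points we need.

A \emph{gallery} of type $(i_1,\dots,i_\ell)$ is a sequence $\sB_0,\dots,\sB_\ell\in H/H_-$ such that $(\sB_{k-1},\sB_k)$ has relative position $s_{i_k}$. Two flags in relative position $\sigma$ are joined by a unique gallery whose type is a given reduced word for $\sigma$, and this gallery depends regularly on its ends.

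Let $O=U_+\sB_-$ be the open cell. For $u\in U_+$, the line of type $i$ through $u\sB_-$ meets $O$ in $u\,e_i(\C)\sB_-$. Therefore the galleries that start at $\sB_-$ and stay in $O$ are exactly those of the form
\begin{equation}\label{eq_gallery}
\sB_k=e_{i_1}(a_1)\cdots e_{i_k}(a_k)\,\sB_-,\qquad a\in(\C^*)^\ell.
\end{equation}

Fix a block word. For $\mathbf p=(p_0,\dots,p_m)\in\check X\times\check F^m$, put
\[
\Gamma_{m+1}=1,\qquad \Gamma_s=\Gamma_{s+1}\,\eta(p_s)\in H_-\quad(1\le s\le m).
\]
By \eqref{eq_bruhat}, $\Gamma_{s+1}p_s\sB_-=\Gamma_s\sB_+$ for $s\ge1$. So the following pieces fit together into one gallery $\mathcal G(\mathbf p)$, which starts at $\sB_-$ and whose type is the block word:
\begin{itemize}
\item block $0$ is the translate by $\Gamma_1$ of the gallery from $\sB_-$ to $p_0\sB_-$;
\item block $s\ge1$ is the translate by $\Gamma_s$ of the gallery from $p_{s-1}\sB_-$ to $\sB_+$.
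\end{itemize}
Let $\mathcal V$ be the open set of those $\mathbf p$ for which $\mathcal G(\mathbf p)$ stays in $O$. By \eqref{eq_gallery}, we obtain a morphism $\Theta\colon\mathcal V\to(\C^*)^\ell$.

\begin{proposition}\label{prop_split}
The map $\Theta$ is an open embedding. At $a=\Theta(\mathbf p)$, we have
\begin{equation}\label{eq_split}
W_{D_i}=\chi_i(p_m),\qquad W_{E_{0,j}}=\zeta_j(p_0),\qquad W_{E_{s,j}}=\zeta_j(p_s)+\chi_j(p_{s-1})\quad(s\ge1).
\end{equation}
\end{proposition}

\begin{proof}
Block $s$ ends at $\Gamma_{s+1}p_s\sB_-$. Hence
\begin{equation}\label{eq_gauss}
\Gamma_{s+1}p_s=u_0\cdots u_s\,\theta_{s+1}'\qquad\text{for some }\theta_{s+1}'\in H_-.
\end{equation}
For $s=m$, this gives $u_0\cdots u_m=p_m$ and $\theta_{m+1}'=1$. For $s\ge1$, comparing \eqref{eq_gauss} for $s$ and $s-1$ gives
\[
u_s\theta_{s+1}'=\theta_s'\,p_{s-1}^{-1}\,\eta(p_s)^{-1}p_s=\theta_s'\,\bigl(\kappa(p_s)\,p_{s-1}\bigr)^{-1}\dot w_0.
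\]
This is the factorization \eqref{eq_bruhat}. By descending induction, $\theta_s'=\theta_s$ and $\kappa(u_s\theta_{s+1})=\kappa(p_s)\,p_{s-1}$. Finally, $u_0\theta_1=\Gamma_1p_0$ gives $\kappa(u_0\theta_1)=\kappa(p_0)$. Now \eqref{eq_split} follows from \eqref{eq_pot}.

Equation \eqref{eq_gauss} recovers $p_m,p_{m-1},\dots,p_0$ successively from $a$. So $\Theta$ is an injective morphism between smooth complex varieties of the same dimension, and hence an open embedding.
\end{proof}

\begin{proposition}\label{prop_visible}
For every $p_0\in\check X$, the point $(p_0,p_+,\dots,p_+)$ lies in $\mathcal V$ for all large $m$.
\end{proposition}

\begin{proof}
At this point $\Gamma_s=\gamma^{m+1-s}$. Blocks $0$ and $1$ consist of the translates by $\gamma^m$ of finitely many flags that do not depend on $m$. By Lemma~\ref{lem_gamma}, these translates converge to $\sB_-\in O$. So they lie in $O$ for large $m$.

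Now let $s\ge2$. Block $s$ is the translate by $\gamma^{m+1-s}$ of a gallery from $p_+\sB_-=\gamma\sB_+$ to $\sB_+$. Write its type as $(j_N^*,\dots,j_1^*)$, and factor $\gamma=f_{j_1}(c_1)\cdots f_{j_N}(c_N)$ with all $c_k>0$. The flags of block $s$ are then
\[
\gamma^{m+1-s}f_{j_1}(c_1)\cdots f_{j_k}(c_k)\,\sB_+,\qquad 0\le k\le N.
\]
Since $m+1-s\ge1$, each of these products lies in $U_-^{>0}\subset H_+\dot w_0H_+$. So the flags lie in $H_+\dot w_0\sB_+=O$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
By Proposition~\ref{prop_visible}, $S\times\{p_+\}^m\subset\mathcal V$ for large $m$. Add up \eqref{eq_split}, with the weight $q_j$ on $E_{0,j}$.
\end{proof}

%------------------------------------------------------------
\section{Proofs of Theorems~\ref{thmC} and \ref{thmD}}\label{sec_proof}

Apply Theorem~\ref{thmB} to the finite set $S=\operatorname{Crit}W_q$, with $m$ large and even. For $p\in S$, put
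\[
\rho_p=\Theta(p,p_+,\dots,p_+).
\]
By Lemma~\ref{lem_gamma} and the Morse lemma, the germ of $W_L$ at $\rho_p$ is the sum of the germ of $W_q$ at $p$, a constant, and a non-degenerate quadratic form in $mN$ further variables. So $\rho_p$ is an isolated critical point with the same Milnor number as $p$. We first locate its factor in $QH^*(Z,q)=QH^*(X,q)\otimes QH^*(F)^{\otimes m}$.

\begin{lemma}\label{lem_idem}
We have $\bigoplus_{p\in S}Q_{\rho_p}=QH^*(X,q)\otimes e_K^{\otimes m}$.
\end{lemma}

\begin{proof}
Regard $\varpi_i$ as a class in $H^2(F)$, and let $\varpi_{s,i}$ be its pull-back from the $s$-th factor. Each local factor defines a character of quantum cohomology, and Theorem~\ref{thm_smith}(1) computes its values on the components of $D$.

Consider first $K\subset F$. Here $[D_i]=\varpi_i$ and $[E_{1,j}]=\varpi_{j^*}$. So the character of $K$ sends $\varpi_i$ to $\chi_i(p_+)$, and $\zeta_j(p_+)=\chi_{j^*}(p_+)$.

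In $Z$ we have $[D_i]=\varpi_{m,i}$. For $s\ge2$, the divisor $E_{s,j}$ is cut out by the invariant pairing between the representations with highest weights $\varpi_j$ and $\varpi_{j^*}$, so $[E_{s,j}]=\varpi_{s-1,j}+\varpi_{s,j^*}$. By \eqref{eq_split}, the character of $\rho_p$ therefore satisfies
\[
\varpi_{m,i}\mapsto\chi_i(p_+),\qquad \varpi_{s-1,j}+\varpi_{s,j^*}\mapsto\chi_j(p_+)+\chi_{j^*}(p_+).
\]
By descending induction on $s$, it sends every $\varpi_{s,i}$ to $\chi_i(p_+)$. The ring $QH^*(F)$ is generated by divisor classes. So on each tensor factor $QH^*(F)$, this character agrees with that of $K$. Hence $Q_{\rho_p}\subset QH^*(X,q)\otimes e_K^{\otimes m}$.

The factors $Q_{\rho_p}$ are distinct. By Theorem~\ref{thm_rietsch}, their dimensions add up to $\dim H^*(X;\C)$, which gives the equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
By Lemma~\ref{lem_idem} and Theorem~\ref{thm_smith}(2), the branes $(L,\rho_p)$ split-generate $\Fuk(X,q;K^m)$. This category is the sum over $p$ of the matrix factorization categories of the germs of $W_L$ at $\rho_p$. Since $mN$ is even, Kn\"orrer periodicity identifies it with $\MF(\check X,W_q)$.

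Let $K'$ be another stabilizer. The potential of $L\times K'$ is $W_L+W_{K'}$. The branes $(L,\rho_p)\times K'$ lie in $\Fuk(X,q;K^m\times K')$, and their Milnor numbers again add up to $\dim H^*(X;\C)$. By Theorem~\ref{thm_smith}, they split-generate this category. They also lie in the image of the fully faithful functor from the split-closed category $\Fuk(X,q;K^m)$. So this functor is an equivalence, and $\Fuk(X,q;K^m)$ is the stable Fukaya category.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmD}]
Compose $\Fuk(X,q)\to\Fuk(X,q;K^m)$ with the equivalence of Theorem~\ref{thmC}. By Lemma~\ref{lem_idem}, each local factor $Q$ of $QH^*(X,q)$ satisfies $Q\otimes e_K^{\otimes m}=Q_{\rho_p}$ for exactly one $p$. The summand of $\Fuk(X,q)$ attached to $Q$ embeds in the block of $p$ as a split-closed triangulated subcategory. By Theorem~\ref{thm_smith}(3), any non-zero object of this subcategory split-generates the whole block.
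\end{proof}

%------------------------------------------------------------
\end{document}
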